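\documentclass[12pt]{amsproc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Spec}{\operatorname{Spec}}

\begin{document}

\title[Bogomolov's theorem modulo $p$]{Bogomolov's boundedness theorem modulo $p$ via foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a complex surface of general type with big cotangent bundle, for instance one with $c_1^2>c_2$. We determine when Bogomolov's theorem on the curves of $X$ survives reduction modulo $p$. If $X$ is not dominated by a finite volume quotient of the bidisc, then on almost all reductions the degree of a curve is bounded linearly in its geometric genus, with a constant independent of $p$. These reductions then have no rational or elliptic curves besides those coming from $X$, and in particular are not uniruled. If $X$ is so dominated, every such bound fails on almost all reductions. The proof rests on two opposite inequalities for invariant curves of foliations in characteristic $p$.
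\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Bogomolov \cite{Bo}, \cite{De} discovered that symmetric differentials control the curves on a complex projective surface $X$ of general type. He showed that if the cotangent bundle $\Omega_X$ is big, which is the case when $c_1^2>c_2$, then the curves of a given geometric genus form a bounded family, and only finitely many of them are rational or elliptic. For $c_1^2>c_2$, Miyaoka \cite{Mi2} later gave an explicit bound for the canonical degree, linear in the genus. Over $\C$, a linear bound with no hypothesis on $\Omega_X$ appears in the recent preprint \cite[\S18.4]{SMT}. The arithmetic side of the matter is much less understood: does Bogomolov's theorem remain true for the reductions of $X$ modulo almost all primes?

This cannot be decided by spreading out, because the curves in question are not known beforehand to have bounded degree. Surfaces of general type do acquire new curves in characteristic $p$. The Fermat surface of degree $d$ is unirational when $p\equiv -1 \bmod d$ \cite{Sh}. The square of a curve over a finite field contains the graphs of the powers of Frobenius, which have fixed genus and unbounded degree. A Hilbert modular surface has complete rational curves in its supersingular locus at the inert primes \cite{BG}.

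It helps to recall where characteristic zero enters. Fix an ample line bundle $H$ on $X$. Bigness of $\Omega_X$ means that there is a section
\begin{equation}\label{omega}
0\neq\omega\in H^0(X,\Sym^m\Omega_X\otimes H^{-1})
\end{equation}
for some $m>0$. A curve whose degree is large compared with its genus must solve the differential equation $\omega=0$, and so lifts to an invariant curve of one of finitely many foliated surfaces. Up to here the characteristic is irrelevant. One concludes by Jouanolou's theorem that the invariant curves of a complex foliation form a bounded family. As Church stresses in \cite[\S2]{Ch}, this last step breaks down in characteristic $p$, where a $p$-closed foliation has invariant curves of arbitrarily large degree.

To state our result, choose a finitely generated subring $R\subset \C$ and a smooth projective model of $(X,H)$ over $S=\Spec R$. For a closed point $s\in S$, let $k$ be an algebraic closure of its residue field, $p$ the characteristic of $k$, and $X_s$ the fibre over $k$. A property holds for \emph{almost all} $s$ if it holds at all closed points of a dense open subset of $S$. When $X$ is defined over a number field, this means at all but finitely many primes. A \emph{curve} on a surface is always integral and closed, and $g(C)$ is the genus of the normalization of $C$.

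Let $\HH$ be the upper half plane. We say that $X$ is \emph{dominated by the bidisc} if there is a dominant rational map $\Gamma\backslash \HH^2\dashrightarrow X$ for some lattice $\Gamma\subset \mathrm{PSL}_2(\R)^2$. Reducible lattices account for domination by a product of two curves. Irreducible lattices give the Hilbert modular surfaces and their compact quaternionic analogues. All three examples above are dominated by the bidisc, and our main theorem says that, when $\Omega_X$ is big, this is the only obstruction.

\begin{theorem}\label{main}
Let $X$ be a smooth complex projective surface of general type with big cotangent bundle, and let $H$ be ample on $X$.
\begin{enumerate}
\item If $X$ is not dominated by the bidisc, there is a constant $A$ such that, for almost all $s$, every curve $C\subset X_s$ satisfies
\begin{equation}\label{bound}
H\cdot C\le A\,(g(C)+1).
\end{equation}
\item If $X$ is dominated by the bidisc, then for every constant $A$ and almost all $s$, some curve on $X_s$ violates \eqref{bound}.
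\end{enumerate}
\end{theorem}

Part (2) does not use the bigness of $\Omega_X$. Part (1) has the following consequence.

\begin{corollary}\label{lang}
In case {\rm (1)}, for almost all $s$ the surface $X_s$ has only finitely many curves of geometric genus at most one, and each of them is the reduction of such a curve on $X$. In particular $X_s$ is not uniruled, not even inseparably.
\end{corollary}

\begin{proof}
These curves have degree at most $2A$. The geometrically integral curves of degree at most $2A$ in the fibres are parametrized by a scheme of finite type over $S$. The geometric genus is a constructible function on it: over the generic point of any integral subscheme, the normalization becomes smooth after a finite field extension, and it then spreads out. So the curves of genus at most one form a constructible set. Its generic fibre is finite by Bogomolov's theorem. After enlarging $R$, the points of this fibre extend to sections over $S$. The complement of these sections is constructible with empty generic fibre, so its image misses a dense open subset of $S$.
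\end{proof}

One also gets a finiteness theorem of Mordell type for the points of $X_s$ over function fields.

\begin{proposition}\label{mordell}
In case {\rm (1)}, fix $g\geq 2$. For almost all $s$ and every smooth projective curve $B$ of genus $g$ over $k$, there are only finitely many morphisms $f:B\to X_s$ with $df\neq0$ whose image has geometric genus at least two.
\end{proposition}

\begin{proof}
If the image has genus $\gamma\ge2$, then $f$ has degree at most $(g-1)/(\gamma-1)$ onto it. So $\deg f^*H\le 3A(g-1)$ by \eqref{bound}. Let $T$ be the Hilbert scheme over $S$ of smooth tricanonical curves $B_t$ of genus $g$. Let $M\to T$ be the scheme of nonconstant morphisms from these curves to the fibres of the model, of degree at most $3A(g-1)$. Both schemes are of finite type over $S$. Hence the set $T'$ of those $t$ for which the evaluation map $B_t\times M_t\to X_t$ is dominant is constructible.

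Suppose that $T'$ meets the generic fibre of $T\to S$. Then over $\C$ there is an irreducible family of nonconstant maps from one curve to $X$, two of which have different images. Restricting the family to an irreducible curve through these two maps, we find that $X$ is dominated by a product of curves, contrary to the hypothesis.

So for almost all $s$ and each $B$, the morphisms in question have only finitely many images. The nonconstant morphisms of bounded degree from $B$ to a smooth curve of genus at least two form a scheme of finite type with zero tangent spaces. They are therefore finite in number.
\end{proof}

Let us indicate what was known. When $c_1^2>2c_2$, work of Miyaoka \cite{Mi1} and Lu--Yau \cite{LY} provides a second differential equation, independent of $\omega=0$. The two equations spread out together, and no foliation has to be studied. The reduction modulo $p$ of rank two bundles on surfaces, and the exceptional behaviour of quotients of the bidisc, were investigated by Shepherd-Barron \cite{SB} and by Ekedahl, Shepherd-Barron and Taylor \cite{EST}. The closest recent work is that of Church \cite{Ch}. He replaces Jouanolou's theorem by a descent along partial Frobenius maps, and proves that certain product-quotient surfaces are not unirational. His surfaces belong to case (2), as do those of \cite{GRR}, and the descent depends on their product structure. As far as we know, for other surfaces without a second equation even the non-uniruledness of almost all reductions was open. In \S\ref{example} we give surfaces in case (1) on which no second symmetric differential equation exists. Our method does not give an explicit set of exceptional primes, and it does not prove (1) without a section \eqref{omega}.

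A word on models. We enlarge $R$ whenever finitely many further objects or identities over $\C$ have to be defined over it, and we use the same letter for a line bundle and its reductions. By Chevalley's theorem, this has no effect on statements about almost all $s$. Constants never depend on $s$.

\section{Outline of the proof of the main theorem}

Let $Z$ be a smooth projective surface over an algebraically closed field. A \emph{foliation} $\sF$ on $Z$ is a morphism $K_\sF^{-1}\to T_Z$, with $K_\sF$ a line bundle, that vanishes at finitely many points only. These are its \emph{singular points}. Locally $\sF$ is generated by a vector field $v$, and a curve is \emph{invariant} if its ideal is preserved by the local generators. Over $\C$, a singular point is \emph{reduced} if $v$ can be scaled so that its linear part has eigenvalues $1$ and $\lambda$ with $\lambda\notin\Q_{>0}$. The value $\lambda=0$ is allowed. By Seidenberg's theorem \cite[Ch.~1]{Br1}, all singular points become reduced after finitely many blow-ups.

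The proof has two halves. The first shows that modulo $p$ an invariant curve cannot have much smaller genus than $K_\sF$ predicts. It is an analogue, for reduction modulo $p$, of McQuillan's refined tautological inequality for entire curves \cite{Mc1}.

\begin{theorem}\label{taut}
Let $\sF$ be a foliation with reduced singularities on a smooth complex projective surface $Z$, let $H$ be ample on $Z$, and let $\varepsilon>0$. There is a constant $c$ such that, for almost all $s$, every invariant curve $C\subset Z_s$ with $H\cdot C>c$ satisfies
\[
K_\sF\cdot C\le 2g(C)-2+\varepsilon\, H\cdot C .
\]
\end{theorem}

The second half produces invariant curves of small genus when $K_\sF$ is nef but not big.

\begin{theorem}\label{exist}
Let $\sF$ be a foliation on a smooth complex projective surface $Z$, and let $H$ be ample on $Z$. Assume that
\begin{equation}\label{hyp}
\begin{gathered}
K_\sF \text{ is nef},\qquad K_\sF^2=0,\qquad \kappa:=K_\sF\cdot K_Z>0,\\
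K_\sF\cdot C=0\ \text{ for every invariant curve } C\subset Z.
\end{gathered}
\end{equation}
There is a constant $c$ such that, for every $d$ and almost all $s$, the surface $Z_s$ contains an invariant curve $C$ with
\[
H\cdot C>d\qquad\text{and}\qquad 2g(C)-2\le \kappa+\frac{c}{p}\,H\cdot C .
\]
\end{theorem}

These theorems are proved in \S\ref{sectaut} and \S\ref{secexist}. They are linked by the following part of the classification of foliated surfaces due to Brunella, McQuillan and Mendes. See \cite{Mc2}, \cite[Ch.~9]{Br1}, \cite{Br2}, \cite{Me}, or the summary in \cite[\S2]{PS}.

\begin{theorem}[Brunella, McQuillan, Mendes]\label{class}
Let $\sF$ be a foliation with reduced singularities on a smooth complex projective surface $Z$ of general type. If $K_\sF$ is not big, then $(Z,\sF)$ is birational to an isotrivial fibration, or to one of the two tautological foliations of $\Gamma\backslash\HH^2$ for an irreducible lattice $\Gamma$. In both cases $Z$ is dominated by the bidisc.
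\end{theorem}

Two lemmas let us pass between $X$ and the foliated surfaces. The first is Bogomolov's construction.

\begin{lemma}\label{web}
Let $\omega$ be as in \eqref{omega}. There are finitely many smooth projective surfaces $Z_i$ with surjective morphisms $\pi_i:Z_i\to X$, foliations $\sF_i$ on $Z_i$ with reduced singularities, and a constant $c$, with the following property. For almost all $s$, every curve $C\subset X_s$ with
\[
H\cdot C>\max\{c,\ m(2g(C)-2)\}
\]
is the birational image of an invariant curve on some $Z_{i,s}$.
\end{lemma}

\begin{proof}
View $\omega$ as a section of $\sO(m)\otimes H^{-1}$ on the bundle of tangent lines of $X$. Let $D_i$ be the components of its zero divisor that dominate $X$, and let $Z_i\to D_i$ be resolutions. Where $\pi_i:Z_i\to X$ is \'etale, the tautological line $\sO(-1)\subset\pi_i^*T_X=T_{Z_i}$ defines a foliation, and it extends to a foliation $\sF_i$ on $Z_i$. We blow up until its singularities are reduced.

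Choose an effective divisor $B$ on $X$ such that, over $X\setminus B$, the zero set of $\omega$ is the union of the $D_i$, each $Z_i\to D_i$ is an isomorphism, and each $\pi_i$ is \'etale. All this persists for almost all $s$. Put $c=H\cdot B$.

A curve $C$ as in the statement is not contained in $B_s$. On its normalization, $\omega$ induces a section of a line bundle of degree $m(2g(C)-2)-H\cdot C<0$, so this section is zero. Hence the tangent lines of $C$ at its smooth points outside $B_s$ trace out a curve in some $Z_{i,s}$. This curve maps birationally to $C$. Its tangent line at a general point is the tautological line, so it is invariant.
\end{proof}

\begin{lemma}\label{transfer}
Let $Z\dashrightarrow X$ be a dominant rational map of smooth complex projective surfaces, with ample line bundles $H_Z$ and $H$. There is a constant $c_1$ such that, for almost all $s$, every curve $C\subset Z_s$ with $H_Z\cdot C>c_1$ is mapped to a curve $D\subset X_s$ with
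\[
g(D)\le g(C),\qquad H_Z\cdot C\le c_1\,H\cdot D.
\]
\end{lemma}

\begin{proof}
Resolve the map by a sequence of blow-ups $b:Z'\to Z$, obtaining $\pi:Z'\to X$ of degree $\delta$. As $\pi^*H$ is big, $n\pi^*H\sim b^*H_Z+E$ for some $n>0$ and some effective $E$. Let $B$ be an effective divisor on $X$ outside which $\pi$ is finite \'etale. If the strict transform $C'$ of $C$ lies in $(E+\pi^*B)_s$, then $H_Z\cdot C$ is bounded. Otherwise $C'$ maps separably, with degree at most $\delta$, onto a curve $D$. Then $g(D)\le g(C)$ and $H_Z\cdot C\le n\,\pi^*H\cdot C'\le n\delta\, H\cdot D$.
\end{proof}

Granting Theorems \ref{taut} and \ref{exist}, we can now deduce the main theorem.

\begin{proof}[Proof of Theorem \ref{main}]
(1) Take the pairs $(Z_i,\sF_i)$ of Lemma \ref{web}. Each $Z_i$ dominates $X$, so it is of general type and is not dominated by the bidisc. By Theorem \ref{class}, $K_{\sF_i}$ is big. Choose an ample $H_i$ on $Z_i$ with $H_i-\pi_i^*H$ ample, and write $nK_{\sF_i}\sim H_i+E$ with $n>0$ and $E$ effective. Apply Theorem \ref{taut} with $\varepsilon=1/(2n)$, and increase its constant $c$ so that $c\geq H_i\cdot E$. For almost all $s$, an invariant curve $C'\subset Z_{i,s}$ with $H_i\cdot C'>c$ is not contained in $E_s$, and therefore
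\[
H_i\cdot C'\le nK_{\sF_i}\cdot C'\le n(2g(C')-2)+\tfrac12 H_i\cdot C'.
\]
Thus every invariant curve satisfies
\[
\pi_i^*H\cdot C'\le H_i\cdot C'\le\max\{c,\ 4n(g(C')-1)\}.
\]
Together with Lemma \ref{web}, this gives \eqref{bound}.

(2) Suppose first that the lattice is reducible. Then $X$ is dominated by a product of two curves, and hence by $Z=B\times B$ for a smooth projective curve $B$ covering both. Let $H_Z$ be the sum of a fibre of each projection. If $s$ has residue field $\mathbb F_q$, the graph of the $q^n$-Frobenius of $B_s$ has genus $g(B)$ and degree $q^n+1$. For large $n$, its image violates \eqref{bound} by Lemma \ref{transfer}.

If the lattice is irreducible, Proposition \ref{modular} in the Appendix shows that $X$ is dominated by a surface $Z$ carrying a foliation that satisfies \eqref{hyp}. Let $d>c_1$. Theorem \ref{exist} and Lemma \ref{transfer} give, for almost all $s$, a curve $D\subset X_s$ with
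\[
\frac{g(D)+1}{H\cdot D}\le c_1\Big(\frac{\kappa+4}{2d}+\frac{c}{2p}\Big).
\]
Given $A>0$, the right side is less than $1/A$ once $d$ is large and finitely many primes are inverted in $R$.
\end{proof}

\begin{remark}\label{test}
The proof of \eqref{bound} used only the bigness of the $K_{\sF_i}$. In view of (2) and Theorem \ref{class}, any single section $\omega$ therefore decides which case occurs: $X$ is in case (1) if and only if none of the foliations $\sF_i$ is birational to an isotrivial fibration or to a tautological foliation of an irreducible quotient of $\HH^2$.
\end{remark}

\section{The tautological inequality modulo $p$}\label{sectaut}

In this section we express $K_\sF\cdot C-(2g(C)-2)$ as a sum of local terms, and bound the positive ones by the order of vanishing of a single auxiliary section. The section is constructed over $\C$, so it serves for all curves and almost all primes at once.

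\subsection{General discussion}
Let $C$ be an invariant curve of a foliation $\sF$ on $Z$, in any characteristic, and let $f:\widetilde C\to Z$ be its normalization. Take a point $Q\in\widetilde C$ with local parameter $t$, and a generator $v$ of $\sF$ near $f(Q)$. Since $v$ has isolated zeros, it induces a nonzero derivation of the function field of $C$. We write this derivation as $h\,d/dt$ and put
\[
z_Q=\ord_Q h .
\]
The induced derivations glue to a rational section of $T_{\widetilde C}\otimes f^*K_\sF$, whence
\begin{equation}\label{degree}
\sum_{Q\in \widetilde C} z_Q=K_\sF\cdot C-(2g(C)-2).
\end{equation}
If $f(Q)$ is not a singular point of $\sF$, then $v(x)=h\,dx/dt$ is a unit for some function $x$ regular at $f(Q)$, and so $z_Q\le0$.

Over $\C$, at most two invariant branches pass through a reduced singular point. In characteristic $p$ there may be infinitely many. For instance, $x\partial_x+\lambda y\partial_y$ leaves the branch $(t^a,\alpha t^b)$ invariant whenever $b=\lambda a$ in $k$. The point is that for large $p$ this equation forces $a+b$ to be large, so that such a branch has high contact with the axes. In general we use the following approximations to the two formal separatrices in place of the axes.

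\begin{lemma}\label{coordinates}
Let $P$ be a reduced singular point of a complex foliation, let $v$ be a local generator with eigenvalues $1$ and $\lambda$, and let $\fm$ be the maximal ideal of $\sO_{Z,P}$. For every $N\ge2$ there are generators $x,y$ of $\fm$ and elements $u_1,u_2\in\sO_{Z,P}$ such that
\begin{equation}\label{normal}
\begin{gathered}
v(x)\equiv u_1x,\quad v(y)\equiv u_2y \pmod{\fm^N},\\
u_1(P)=1,\qquad u_2(P)=\lambda .
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
As $\lambda\ne1$, the linear part of $v$ is diagonalizable, which is the case $N=2$. Suppose that \eqref{normal} holds for $N$. After changing $u_1,u_2$ by elements of $\fm^{N-1}$, we have
\[
v(x)\equiv u_1x+\alpha y^N,\qquad v(y)\equiv u_2y+\beta x^N \pmod{\fm^{N+1}}
\]
with $\alpha,\beta\in\C$. Replace $x$ by $x-\alpha y^N/(N\lambda-1)$ and $y$ by $y-\beta x^N/(N-\lambda)$. The denominators are nonzero because $\lambda\notin\Q_{>0}$, and \eqref{normal} now holds modulo $\fm^{N+1}$.
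\end{proof}

Now let $(Z,\sF)$ be as in Theorem \ref{taut}. Fix $\mu\ge1$ such that
\begin{equation}\label{mu}
\fm^\mu\subset (v(x),v(y))
\end{equation}
at every singular point. The ideal on the right defines the zero scheme of $v$, so $\mu$ is independent of the coordinates, and in particular of $N$. Given $N$, choose coordinates as in Lemma \ref{coordinates} at each singular point $P$, and set
\[
J_P=(xy)+\fm^N .
\]
This ideal has colength $2N-1$.

Enlarge $R$ so that the singular points extend to disjoint sections over $S$, on which the zero scheme of the foliation is supported. We may assume that $x,y$ generate the ideal of each section in a neighbourhood of it, and that \eqref{normal} and \eqref{mu} hold there. Finally, for each singular point we invert in $R$ the finitely many nonzero complex numbers
\begin{equation}\label{invert}
b-\lambda a,\qquad a,b\in\{1,\dots,N-1\}.
\end{equation}

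\begin{proposition}\label{local}
With these choices, let $C\subset Z_s$ be an invariant curve, and let $Q\in\widetilde C$ lie over a singular point $P$. Then
\[
z_Q\le\frac{\mu}{N}\,\ord_Q J_P,
\]
where $\ord_QJ_P$ is the least order at $Q$ of an element of $J_P$.
\end{proposition}

We first derive the inequality from this estimate.

\begin{proof}[Proof of Theorem \ref{taut}]
Let $r$ be the number of singular points. If $r=0$, the theorem follows from \eqref{degree}. Otherwise put $N=\lfloor n^2/(6r)\rfloor$, where $n$ is so large that
\[
h^0(Z,nH)\ge n^2/3,\qquad N\ge2,\qquad \mu n/N\le\varepsilon .
\]
Since $r(2N-1)<n^2/3$, there is a nonzero section $\sigma$ of $nH$ whose germ at each singular point $P$ lies in $J_P$. For almost all $s$, the reduction $\sigma_s$ is nonzero and has the same property.

Put $c=nH^2$. A curve $C\subset Z_s$ with $H\cdot C>c$ is not a component of the divisor of $\sigma_s$. If it is invariant, then \eqref{degree} and Proposition \ref{local} give
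\[
K_\sF\cdot C-(2g(C)-2)\le\frac{\mu}{N}\sum_{Q\in\widetilde C}\ord_Q f^*\sigma_s=\frac{\mu n}{N}\,H\cdot C\le\varepsilon\,H\cdot C. \qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{local}}
Restrict all functions to $\widetilde C$, and write a prime for $d/dt$. Let $a=\ord_Qx$, $b=\ord_Qy$ and $e=\min\{a,b\}$. One of $a,b$ may be infinite, but $1\le e<\infty$. We have
\[
\ord_QJ_P=\min\{a+b,\ Ne\},\qquad v(x)=hx',\qquad v(y)=hy'.
\]

\emph{Case 1: $a+b\ge Ne$.} As $x'$ and $y'$ are regular at $Q$, both $v(x)$ and $v(y)$ have order at least $z_Q$. By \eqref{mu}, one of them has order at most $\mu e$. Hence $z_Q\le\mu e=(\mu/N)\ord_QJ_P$.

\emph{Case 2: $a+b<Ne$.} Now $a$ and $b$ are finite, and every element of $\fm^N$ has order greater than both. So \eqref{normal} gives
\begin{equation}\label{logder}
h\,\frac{x'}{x}=1+O(t),\qquad h\,\frac{y'}{y}=\lambda+O(t).
\end{equation}
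A logarithmic derivative has at most a simple pole, so the first equation shows that $z_Q\le1$. Eliminating $h$ from \eqref{logder}, we get
\[
(1+O(t))\,\frac{ty'}{y}=(\lambda+O(t))\,\frac{tx'}{x}.
\]
At $t=0$ this reads $b=\lambda a$ in $k$. The numbers \eqref{invert} are nonzero in $k$, so $\max\{a,b\}\ge N$. Therefore $\ord_QJ_P=a+b\ge N$, and $z_Q\le 1\le(\mu/N)\ord_QJ_P$. \qed

\section{Invariant curves of small genus}\label{secexist}

The aim of this section is Theorem \ref{exist}. In the first two subsections, $Z$ is a smooth projective surface over an algebraically closed field of characteristic $p>0$, with an ample line bundle $H$ and a foliation $\sF$. No assumption is made on the singular points.

\subsection{An upper bound for the genus}
Section \ref{sectaut} bounded the numbers $z_Q$ from above. In characteristic $p$ they can also be bounded from below, because a pole of $h$ forces a deep singularity of the curve. For other inequalities on invariant curves in arbitrary characteristic, see \cite{EK}.

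\begin{lemma}\label{genus}
Every invariant curve $C\subset Z$ satisfies
\[
p\,(2g(C)-2)\le \big(K_Z+C+(p-1)K_\sF\big)\cdot C .
\]
\end{lemma}

\begin{proof}
Let $c_Q$ be the order at $Q\in\widetilde C$ of the conductor of $\widetilde C\to C$. By adjunction,
\[
\sum_Qc_Q=(K_Z+C)\cdot C-(2g(C)-2).
\]
In view of \eqref{degree}, it suffices to prove that $c_Q\ge(p-1)e$ for every $Q$, where $e=-z_Q$. We may assume $e\ge1$.

The conductor is an ideal of the normalization contained in $\sO_C$. So for each $n\ge c_Q$ there is $\varphi\in\sO_{C,f(Q)}$ with $\ord_Q\varphi=n$. Since $v$ preserves $\sO_{C,f(Q)}$, all the functions $v^j(\varphi)$ are regular at $Q$. On the other hand, if the order of a function at $Q$ is prime to $p$, then $v$ lowers that order by exactly $e+1$.

If $p$ divided $e+1$, we could take $n$ prime to $p$, and $v^j(\varphi)$ would have order $n-j(e+1)$ for all $j$. This is impossible, so $p\nmid e+1$. Choose $n$ with $c_Q\le n\le c_Q+p-1$ and $n\equiv-(e+1)\bmod p$. Then $n-j(e+1)$ is prime to $p$ for $0\le j\le p-2$, and hence
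\[
0\le\ord_Qv^{p-1}(\varphi)=n-(p-1)(e+1)\le c_Q-(p-1)e. \qedhere
\]
\end{proof}

\subsection{Existence of an invariant curve}
The proof of the next statement distinguishes two cases, which for a Hilbert modular surface correspond to the inert and the split primes. The link between nefness and $p$-closedness is the one that appears for those surfaces in \cite{EST}.

\begin{proposition}\label{curve}
Assume that $K_\sF^2=0$, that $K_\sF\cdot H>0$, and that $\kappa=K_\sF\cdot K_Z$ satisfies $0<\kappa<p$. Then there is an invariant curve $C$ with
\[
K_\sF\cdot C\ne0\qquad\text{and}\qquad K_\sF\cdot C\le\kappa .
\]
\end{proposition}

\begin{proof}
\emph{Case 1: $K_\sF$ is not nef.} Take a curve $C$ with $K_\sF\cdot C<0$. By the Hodge index theorem, two classes of nonnegative square and positive degree have nonnegative intersection, so $C^2<0$. If $F$ denotes a local equation of $C$, the functions $v(F)|_C$ define a section of $(K_\sF+C)|_C$. This line bundle has negative degree. So the section vanishes, which means that $C$ is invariant.

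\emph{Case 2: $K_\sF$ is nef.} For a function $u$ one has $(uv)^p\equiv u^pv^p$ modulo $\sO_Z\,v$. Hence the bivectors $v\wedge v^p$ define a section of $(p+1)K_\sF-K_Z$. This class has intersection $-\kappa<0$ with the nef class $K_\sF$, so the section is zero and $\sF$ is $p$-closed.

Let $q:Z\to W$ be the quotient by $\sF$, so that $\sO_W$ consists of the functions killed by $v$. By \cite{RS}, \cite{Ek}, the surface $W$ is normal and projective, $q$ is finite and purely inseparable of degree $p$, and away from the singular points of $\sF$ we have
\[
q^*K_W\sim K_Z+(p-1)K_\sF .
\]
The $p$-th powers of the transition functions of $K_\sF$ define a line bundle $L$ on $W$ with $q^*L=pK_\sF$. Let $\rho:Y\to W$ be a resolution and put $M=\rho^*L$. Then $M$ is nef and $M^2=0$. The projection formula gives
\[
K_Y\cdot M=K_W\cdot L=\tfrac1p\big(K_Z+(p-1)K_\sF\big)\cdot pK_\sF=\kappa .
\]
In particular $M$ is not numerically trivial, so $h^2(K_Y+nM)=h^0(-nM)=0$ for $n>0$. By Riemann--Roch,
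\[
h^0(Y,K_Y+nM)\ge\chi(\sO_Y)+n\kappa/2,
\]
which is positive for large $n$. An effective divisor in $|K_Y+nM|$ has intersection $\kappa$ with the nef class $M$. So it has a component $G$ with $0<M\cdot G\le\kappa$. The image $C'=\rho(G)$ is a curve, and $0<L\cdot C'\le\kappa$.

Let $C$ be the reduced preimage of $C'$ in $Z$, and let $\delta\in\{1,p\}$ be the degree of $C\to C'$. Then $p\,K_\sF\cdot C=\delta\,L\cdot C'$. As $0<L\cdot C'<p$, we must have $\delta=p$ and $0<K_\sF\cdot C\le\kappa$.

It remains to see that $C$ is invariant. If it were not, then at the generic point of $C$ we could scale $v$ so that $v(F)=1$. Since $v^p$ is a multiple of $v$ and kills $F$, we would have $v^p=0$. For every $\varphi\in\sO_{Z,C}$, the function
\[
\sum_{j=0}^{p-1}\frac{(-F)^j}{j!}\,v^j(\varphi)
\]
would then be killed by $v$ and congruent to $\varphi$ modulo $F$. This would give $\delta=1$, a contradiction.
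\end{proof}

\subsection{Proof of Theorem \ref{exist}}
We return to the complex surface $Z$ of the theorem. The class $K_\sF$ is nef and not numerically trivial, so $\eta=K_\sF\cdot H$ is positive. Intersection numbers are constant in the model. Hence for almost all $s$, Proposition \ref{curve} gives an invariant curve $C\subset Z_s$ with $0\neq K_\sF\cdot C\le\kappa$.

Put $\tau=K_\sF\cdot C/\eta$. The class $C-\tau H$ is orthogonal to the nonzero isotropic class $K_\sF$, so its square is at most zero by the Hodge index theorem. Therefore
\[
C^2\le2\tau\,H\cdot C\le(2\kappa/\eta)\,H\cdot C .
\]
Choose $c_0>0$ with $c_0H-K_Z$ ample. It remains ample for almost all $s$, and Lemma \ref{genus} gives
\[
p\,(2g(C)-2)\le(c_0+2\kappa/\eta)\,H\cdot C+(p-1)\kappa .
\]
This is the required bound for the genus.

Now fix $d$, and consider the scheme of geometrically integral curves of degree at most $d$ in the fibres of the model. It is of finite type over $S$. On it, invariance is a closed condition and the degree of $K_\sF$ is locally constant. So the points of $S$ whose geometric fibre contains an invariant curve with $H\cdot C\le d$ and $K_\sF\cdot C\ne0$ form a constructible set. By the last condition in \eqref{hyp}, this set does not contain the generic point. Hence $H\cdot C>d$ for almost all $s$. \qed

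\section{An example}\label{example}

We exhibit surfaces in case (1) of Theorem \ref{main} on which all symmetric differentials vanish along one and the same foliation. For such a surface, spreading out symmetric differentials cannot bound the invariant curves of that foliation.

Fix a squarefree polynomial $f(x)\in\C[x]$ of degree six. The equations
\begin{equation}\label{family}
w^2=f(x),\qquad z^2=x-t
\end{equation}
define a family of curves of genus five over the $t$-line. There is a number $c_f$ with the following property: if the family becomes semistable after a base change of degree $\delta$, then the relative canonical class of its relatively minimal model has square $\delta c_f$. Choose an even integer $n>9c_f/2$, and a hyperelliptic curve $T:u^2=P(t)$ with $2g(T)-2>n$. Let $D\subset T$ consist of $n$ points at which $t$ is finite and $f(t)\neq0$. Take a rational function $\varphi$ on $T$ whose order is odd exactly at the points of $D$. Let $X$ be a smooth projective model of the surface
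\[
y^2=\varphi\, f(x),\qquad z^2=x-t,
\]
chosen so that $X\to\PP^1_x\times T$ is a morphism. It is of general type, being fibred in curves of genus five over a curve of genus at least two.

\begin{proposition}
The surface $X$ has big cotangent bundle and belongs to case {\rm (1)} of Theorem \ref{main}. Every symmetric differential of positive degree on $X$ restricts to zero on the general fibre of $X\to T$.
\end{proposition}

\begin{proof}
Consider the forms $q(x)\,dx^2/f(x)$ with $\deg q\le2$. Such a form can have a pole along a curve $E\subset X$ only if $\ord_Ef(x)=1$, and the pole is then simple. In that case $\ord_E\varphi$ is odd, so $E$ lies over $D$. We thus obtain a nonzero map from the pull-back of $\sO_{\PP^1}(2)\boxtimes K_T(-D)$ to $\Sym^3\Omega_X$. This pull-back is big. So there is a section \eqref{omega} which is a rational multiple of a power of $dx^2\,dt$, and its foliations $\sF_i$ are the two fibrations over $T$ and over $\PP^1_x$.

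The fibres of these fibrations cover the hyperelliptic curves
\[
\xi^2=f(x)(x-t)\quad(t\text{ fixed}),\qquad \xi^2=P(t)(x-t)\quad(x\text{ fixed}),
\]
respectively, and both of these families vary in moduli. A curve covers only finitely many curves of genus at least two, so neither fibration is isotrivial. Their leaves are algebraic, so they are not tautological foliations of an irreducible quotient either. By Remark \ref{test}, $X$ is in case (1).

Now let $\theta$ be a symmetric differential of degree $m>0$ on $X$, and suppose that its restriction $a$ to the fibres over $T$ is nonzero. Let $\widetilde T\to T$ be the double cover defined by $\sqrt\varphi$. Then $X$ is birational to the quotient, by an involution, of the pull-back of \eqref{family} to $\widetilde T$, with $w=y/\sqrt\varphi$. Each fibre over $D$ is smooth and contains twelve fixed points, those with $w=0$. At each of them the involution is $(\sigma,w)\mapsto(-\sigma,-w)$, for a suitable local parameter $\sigma$ on $\widetilde T$.

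The minimal resolution of the quotient has a chart with coordinates $w^2$ and $\sigma/w$, and $\theta$ is regular there. Along the fibres, the differentials of these coordinates are $2w\,dw$ and $-\sigma w^{-2}dw$. Give $w$ weight $1$ and $\sigma$ weight $3$. It follows that the power series $a/dw^m$ has weighted order at least $m$. So if $a$ vanishes to order exactly $j$ along the fibre $\sigma=0$, then $\sigma^{-j}a$ restricts to a nonzero $m$-canonical form on that fibre with twelve zeros of order at least $m-3j$. Hence $12(m-3j)\le8m$, that is, $j\ge m/9$.

Pass to a cover of $\widetilde T$, of degree $\delta$ say, over which the family is semistable. Let $K$ be the relative canonical class of the relatively minimal model, and $\Phi$ a fibre. Then $K$ is nef by Arakelov's theorem, $K^2=4\delta c_f$ and $K\cdot\Phi=8$. The form $a$ is a section of $mK$ vanishing on fibres of total multiplicity at least $\delta nm/9$. Intersecting with $K$ gives $4\delta c_fm\ge8\delta nm/9$, which contradicts the choice of $n$.
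\end{proof}

\section{Appendix: the foliation of an irreducible quotient}

For the reader's convenience we verify \eqref{hyp} for irreducible lattices. These facts are well known; compare \cite[\S9]{Br3}.

\begin{proposition}\label{modular}
Every irreducible lattice in $\mathrm{PSL}_2(\R)^2$ has a subgroup $\Gamma$ of finite index such that $\Gamma\backslash\HH^2$ has a smooth projective compactification $Z$ on which the foliation $dz_2=0$ satisfies \eqref{hyp}.
\end{proposition}

\begin{proof}
The lattice is arithmetic \cite{Ma}. Take a neat subgroup $\Gamma$ of finite index, and a smooth projective toroidal compactification $Z$. Its boundary $\Delta$ is empty if $\Gamma$ is cocompact. Otherwise $\Delta$ is covered by charts with coordinates $(u,w)$, in which $\Delta=\{uw=0\}$ and
\[
2\pi i\,dz_j=\alpha_j\frac{du}{u}+\beta_j\frac{dw}{w}\qquad(j=1,2),
\]
with nonzero constants $\alpha_j,\beta_j$ and $\alpha_1\beta_2\ne\alpha_2\beta_1$; see \cite[Ch.~II]{vdG}. Here the cusp has been moved to infinity, and $dz_j$ is well defined near it up to a constant factor.

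Consequently $\Omega_Z(\log\Delta)=K_1\oplus K_2$, where $K_j$ is locally generated by $dz_j$ and has degree zero on each component of $\Delta$. In a boundary chart, $\partial/\partial z_1$ is a constant multiple of $\beta_2u\partial_u-\alpha_2w\partial_w$, which vanishes only at the origin. So the foliation $\sF$ given by $dz_2=0$ has $K_\sF=K_1$.

The Poincar\'e metrics on the $K_j$ are good in the sense of Mumford \cite{Mu}. Hence the intersection numbers of the $K_j$ with each other, and with curves not contained in $\Delta$, are integrals of the forms $dx_j\wedge dy_j/(2\pi y_j^2)$, where $z_j=x_j+iy_j$. It follows that $K_1$ is nef, that $K_1^2=0$, and that
\[
K_1\cdot K_Z=K_1\cdot(K_1+K_2-\Delta)=K_1\cdot K_2>0 .
\]
Finally, $\Gamma$ has dense projection to the second factor, so every leaf of $\sF$ in $\Gamma\backslash\HH^2$ is dense. All invariant curves therefore lie in $\Delta$, where $K_1$ has degree zero.
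\end{proof}

\end{document}
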